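\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\C{\mathbb{C}}
\newcommand\ov{\overline}
\DeclareMathOperator{\df}{def}

\begin{document}

\title{K\"ahler and quasi-K\"ahler groups of positive deficiency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14F35, 32Q15, 20F05 (Primary); 20J05, 57K20 (Secondary)}


\begin{abstract}
We classify the quasi-K\"ahler groups that can be presented with more generators than relations. They are the orbifold fundamental groups of algebraic curves with positive first Betti number, and the torsion-free extensions of free products of finitely many cyclic groups with infinite cyclic kernel. The K\"ahler groups among them are the orbifold groups of compact curves of positive genus. This settles the case of deficiency one left open by Kotschick, and determines all one-relator quasi-projective groups.
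\end{abstract}

\maketitle

\section{Introduction}

A group is called \emph{K\"ahler} if it is the fundamental group of a compact K\"ahler manifold. It is called \emph{quasi-K\"ahler} if it is the fundamental group of the complement of a normal crossing divisor, possibly empty, in such a manifold. The second class contains the fundamental groups of all smooth complex quasi-projective varieties. The \emph{deficiency} $\df(G)$ of a finitely presented group $G$ is the maximum, over its finite presentations, of the number of generators minus the number of relations. Thus a one-relator group has positive deficiency unless it is finite cyclic.

The study of K\"ahler groups with few relations goes back to Gromov \cite{gromov} and Green--Lazarsfeld \cite{gl}. Answering a question of Arapura \cite{ara95}, Biswas and Mj \cite{bm} showed that the infinite one-relator K\"ahler groups are the orbifold groups of compact curves of positive genus with at most one cone point. Kotschick \cite{kot} then classified the K\"ahler groups of deficiency at least two. In deficiency one he proved that the Albanese image is a curve, but he could identify the group only under an extra hypothesis such as coherence. He expected this hypothesis to be unnecessary \cite[Section 5.1]{kot}. In the non-compact setting, classifications have been obtained within special families, for instance right-angled Artin groups \cite{dps} and their weighted versions \cite{lx}. Varieties whose fundamental group is a free product of cyclic groups are studied in \cite{ce}. We know of no earlier classification of quasi-projective groups with a single relation.

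We treat all positive deficiencies, without assuming compactness. In what follows $k\geq 0$ and $m_1,\dots,m_k\geq 2$ are integers, and $\Z^{*r}$ is the free group of rank $r$. Our main result is the following (see Theorem \ref{main} and Section \ref{examples}).

\begin{theorem}\label{intro-main}
Let $G$ be a finitely presented group of positive deficiency. Then $G$ is quasi-K\"ahler if and only if it is isomorphic to a group of one of the following types:
\begin{enumerate}
\item[(I)] $\langle a_1,b_1,\dots,a_g,b_g,c_1,\dots,c_k \mid \prod_{i=1}^g[a_i,b_i]\prod_{j=1}^k c_j,\ c_1^{m_1},\dots,c_k^{m_k}\rangle$, with $g\geq 1$;
\item[(II)] $\Z^{*r}*\Z/m_1*\dots*\Z/m_k$, with $r\geq 1$;
\item[(III)] $\langle z,x_1,\dots,x_r,u_1,\dots,u_k\mid x_izx_i^{-1}=z^{\epsilon_i},\ u_j^{m_j}=z \text{ for all } i,j\rangle$, with $r\geq 0$ and $\epsilon_i=\pm1$.
\end{enumerate}
Moreover, $G$ is K\"ahler if and only if it is isomorphic to a group of type {\rm (I)}.
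\end{theorem}

The three types have deficiency $2g-1$, $r$ and $1$ respectively. All of them are realized by smooth quasi-projective varieties, and type (I) by projective ones. The theorem does not extend to deficiency zero, as $\Z^3$ and $\Z^{*2}\times\Z^{*2}$ show.

Two special cases deserve separate statements. The first confirms Kotschick's expectation, and the second extends the theorem of Biswas and Mj to open manifolds.

\begin{cor}\label{intro-def1}
The K\"ahler groups of deficiency one are exactly the groups of type {\rm (I)} with $g=1$. The only torsion-free one is $\Z^2$.
\end{cor}

\begin{cor}\label{intro-1rel}
A one-relator group is quasi-K\"ahler if and only if it is quasi-projective, if and only if it is isomorphic to one of
\begin{enumerate}
\item $\langle a_1,b_1,\dots,a_g,b_g\mid(\prod_{i=1}^g[a_i,b_i])^m\rangle$, with $g,m\geq 1$;
\item $\Z^{*r}*\Z/m$, with $r\geq0$ and $m\geq1$;
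\item $\langle a,b\mid a^m=b^n\rangle$, with $m,n\geq 2$;
\item $\langle a,b\mid ab^ma^{-1}=b^{\pm m}\rangle$, with $m\geq1$.
\end{enumerate}
\end{cor}

The difficulty in deficiency one is removed by a result about $2$-complexes, which involves no complex geometry (see Theorem \ref{tower}). Recall that a group is \emph{locally indicable} if each of its non-trivial finitely generated subgroups maps onto $\Z$.

\begin{theorem}\label{intro-tower}
If the universal cover of a finite connected $2$-complex $K$ has vanishing second $\ell^2$-Betti number, then $\pi_1(K)$ is locally indicable.
\end{theorem}

Jaikin-Zapirain and Linton \cite{jl} proved local indicability for groups of cohomological dimension two with $b_2^{(2)}=0$ that satisfy the strong Atiyah conjecture. The point of Theorem \ref{intro-tower} is that this conjecture is not assumed.

The proof of Theorem \ref{intro-main} runs as follows. A pencil on a quasi-K\"ahler manifold gives a surjection from its fundamental group $G$ onto the orbifold group of a curve, with finitely generated kernel $N$. If $N$ is finite, an argument of Kotschick shows that it is trivial. If $N$ is infinite, Theorem \ref{intro-tower} allows us to apply the homological coherence theorem of \cite{jl}, and $N$ turns out to be free. This is done in Section \ref{sec-groups}.

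In Section \ref{sec-pencils} we construct a pencil for which $N$ is cyclic. If some finite cover has first Betti number at least three, we find such a pencil on a further cover and push it down. Otherwise a pencil exists for elementary reasons, and the monodromy theorem forces its kernel to be cyclic.

Section \ref{sec-orb} reads off the presentations and realizes them by varieties.

\section{Preliminaries}

We collect the known results that will be used. Cohomological dimension is written ${\rm cd}$; our reference for the cohomology of groups is \cite{brown}.

\subsection{Deficiency and $\ell^2$-Betti numbers}

A finitely presented group $G$ is the fundamental group of a finite $2$-complex with Euler characteristic $1-\df(G)$, and of none with smaller Euler characteristic. Taking finite covers shows that positive deficiency is inherited by subgroups of finite index. Also, for every field $\mathbb K$,
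\begin{equation}\label{morse}
\df(G)\,\leq\, b_1(G;\mathbb K)-b_2(G;\mathbb K).
\end{equation}

Let $L$ be a finite connected $2$-complex and $\pi_1(L)\to G$ a homomorphism with image $J$. Then $\ell^2G$ is a local system on $L$. Let $b_i^{(2)}(L;G)\geq0$ be the von Neumann dimension of the $i$-th reduced homology of $C_*(L;\ell^2G)$. By \cite[Theorems 1.12 and 1.35]{luck},
\begin{equation}\label{euler}
\chi(L)=b_0^{(2)}(L;G)-b_1^{(2)}(L;G)+b_2^{(2)}(L;G),\qquad b_0^{(2)}(L;G)=1/|J|,
\end{equation}
where $1/\infty=0$, and $b_2^{(2)}(L;G)=0$ if and only if $H_2(L;\ell^2G)=0$. When $G=\pi_1(L)$ we write $b_i^{(2)}(L)$. This equals $b_i^{(2)}(G)$ for $i\leq1$, and for all $i$ if $L$ is aspherical.

\begin{theorem}[{L\"uck, Gaboriau; \cite[Theorem 7.2]{luck}, \cite{gab}}]\label{lg}
If a finitely presented group $G$ has an infinite finitely generated normal subgroup of infinite index, then $b_1^{(2)}(G)=0$.
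\end{theorem}

\begin{theorem}[{\cite[Theorem 1.2]{jl}}]\label{jl}
Let $G$ be a locally indicable group with ${\rm cd}(G)\leq2$ and $b_2^{(2)}(G)=0$. Then every finitely generated subgroup of $G$ is of type $FP_2$ over $\Z$.
\end{theorem}

\subsection{Quasi-K\"ahler manifolds}

A quasi-K\"ahler manifold is written $X=\ov X\setminus D$, with $\ov X$ compact, connected and K\"ahler, and $D$ a simple normal crossing divisor. A connected finite cover $X_1$ of $X$ is again quasi-K\"ahler: one extends it to a branched cover of $\ov X$ and resolves singularities. If the cover is Galois, we take the resolution to be equivariant. Invariant meromorphic functions on $\ov X_1$ then descend to $\ov X$.

Put $\Omega^p(X)=H^0(\ov X,\Omega^p_{\ov X}(\log D))$ and $q(X)=\dim H^0(\ov X,\Omega^1_{\ov X})$. We need three facts from mixed Hodge theory (\cite{del}, \cite[Chapter 4]{ps}).
\begin{enumerate}
\item[(H1)] The forms in $\Omega^p(X)$ are closed, and $\Omega^p(X)\to H^p(X;\C)$ is injective.
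\item[(H2)] $b_1(X)=\dim\Omega^1(X)+q(X)$. In particular $b_1(X)\geq 2q(X)$.
\item[(H3)] In $H^2(X;\C)$, the subspace $\Omega^2(X)$ meets the complex conjugate of $H^0(\ov X,\Omega^2_{\ov X})$ only in $0$.
\end{enumerate}

\begin{theorem}[{\cite[Theorem 1.1]{bw}}]\label{bw}
If $X$ is quasi-K\"ahler, the set of characters $\rho\in{\rm Hom}(\pi_1(X),\C^*)$ with $H^1(X;\C_\rho)\neq0$ is a finite union of translates of subtori.
\end{theorem}

Results of this kind for open manifolds originate with Arapura \cite{ara97}.

\begin{theorem}[{Monodromy theorem; \cite[Chapter 11]{ps}}]\label{mono}
Consider a proper holomorphic map from a K\"ahler manifold onto a disc, which is a submersion away from the central fiber. The monodromy $T$ on the first rational cohomology of a smooth fiber satisfies $(T^m-1)^2=0$ for some $m\geq1$.
\end{theorem}

\subsection{Orbifold groups and pencils}\label{prelim-orb}

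Let $C$ be a smooth connected complex algebraic curve with cone points $p_1,\dots,p_k$ of orders $m_1,\dots,m_k$. Its \emph{orbifold group} $Q$ is the quotient of $\pi_1(C\setminus\{p_1,\dots,p_k\})$ by the relations $c_j^{m_j}=1$, where $c_j$ is a loop around $p_j$. We have $b_1(Q)=b_1(C)$. If $C$ is compact, $Q$ has the form (I), with $g=0$ allowed. Otherwise it has the form (II), with $r=0$ allowed.

Suppose that $Q$ is infinite. The following facts are standard (see \cite[Section 2]{scott}). The group $Q$ acts faithfully, holomorphically and properly discontinuously on the plane or the disc, with quotient $C$. The non-trivial point stabilizers are the conjugates of the groups $\langle c_j\rangle$, and the latter are pairwise non-conjugate maximal finite subgroups. There is a torsion-free normal subgroup of finite index in $Q$. It is the fundamental group of a closed orientable surface of positive genus if $C$ is compact, and is free otherwise. If $b_1(Q)\geq3$, then $Q$ is a non-elementary Fuchsian group, and so has no non-trivial cyclic normal subgroup.

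\begin{defn}
Let $X$ be quasi-K\"ahler and let $h$ be a non-constant meromorphic function on $\ov X$. Choose a composition of blow-ups $\ov X{}'\to\ov X$ that resolves the indeterminacy of $h$, such that the preimage of $D$ has simple normal crossings. The preimage $X'$ of $X$ has the same fundamental group as $X$, and $\Omega^1(X')=\Omega^1(X)$. The Stein factorization of $h$ gives a map $\ov f:\ov X{}'\to\ov C$ with connected fibers onto a compact curve. We call its restriction $f:X'\to C:=\ov f(X')$ a \emph{pencil} on $X$, with \emph{base} $C$. The \emph{fiber group} of the pencil is the image of $\pi_1(F)\to\pi_1(X)$, where $F$ is a general fiber of $f$.
\end{defn}

Give $p\in C$ the order equal to the gcd of the multiplicities of the components of the divisor $f^*(p)$. The next lemma is well known (see \cite{cko}); we recall why it holds in our setting.

\begin{lemma}\label{exact}
The fiber group $N$ of a pencil is a finitely generated normal subgroup of $\pi_1(X)$, and $\pi_1(X)/N$ is the orbifold group of the base.
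\end{lemma}

\begin{proof}
Over the complement $C^\circ\subset C$ of a finite set, $\ov f$ is a submersion on $\ov X{}'$ and on every stratum of the boundary divisor. By Ehresmann's theorem, $X^\circ=f^{-1}(C^\circ)$ is a fiber bundle over $C^\circ$. Its fiber $F$ is the complement of a normal crossing divisor in a compact connected manifold. So $\pi_1(F)$ is finitely generated, and $\pi_1(F)\to\pi_1(X^\circ)\to\pi_1(C^\circ)\to1$ is exact. One obtains $\pi_1(X)$ from $\pi_1(X^\circ)$ by killing the meridians of the components of the fibers over the points $p\in C\setminus C^\circ$. The meridian of a component of multiplicity $e$ maps to the $e$-th power of a loop around $p$. The lemma follows.
\end{proof}

\section{Groups of Positive Deficiency}\label{sec-groups}

We begin with Theorem \ref{intro-tower}. Its proof uses towers of infinite cyclic covers, as in Howie's work \cite{howie}, but with coefficients in the regular representation of the group at the bottom of the tower. The final comparison of Euler characteristics is modeled on Wise's proof that non-positive immersions imply local indicability \cite{wise}. The relation between towers and $b_2^{(2)}$ is also studied in \cite{al}. The first lemma is an argument of Adams \cite{adams}, with twisted coefficients.

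\begin{lemma}\label{adams}
Let $L$ be a $2$-complex and $M$ a local system of abelian groups on $L$ with $H_2(L;M)=0$. Let $L'$ be a subcomplex of $L$ or of an infinite cyclic cover of $L$, and pull $M$ back to $L'$. Then $H_2(L';M)=0$.
\end{lemma}

\begin{proof}
In a $2$-complex, $H_2$ is the group of $2$-cycles, so its vanishing passes to subcomplexes. It remains to treat an infinite cyclic cover $\widehat L$. Let $t$ generate the deck group. As the coefficients come from $L$, the complex $C_*(\widehat L;M)$ consists of $\Z[t^{\pm1}]$-modules, and its quotient by $t-1$ is the complex $C_*(L;M)$. Choosing a lift of each cell identifies $C_i(\widehat L;M)$ with the module of Laurent polynomials in $t$ with coefficients in $C_i(L;M)$. So multiplication by $t-1$ is injective, and no non-zero chain is divisible by all powers of $t-1$.

Suppose that $c$ is a non-zero $2$-cycle of $\widehat L$. Write $c=(t-1)^nc'$ with $c'$ not divisible by $t-1$. Then $c'$ is a cycle, and its image in $C_2(L;M)$ is a non-zero cycle. This contradicts the hypothesis.
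\end{proof}

\begin{theorem}\label{tower}
Let $K$ be a finite connected $2$-complex with $b_2^{(2)}(K)=0$. Then $K$ is aspherical and $G=\pi_1(K)$ is locally indicable.
\end{theorem}

\begin{proof}
Asphericity is well known: $\pi_2(K)=H_2(K;\Z G)$ is contained in $H_2(K;\ell^2G)=0$.

After a homotopy equivalence we may assume that $K$ is a simplicial $2$-complex. Let $H\subset G$ be a finitely generated subgroup with finite abelianization. We must show that $H$ is trivial. Finitely many of the relations of $H$ already make the abelianization finite, so $H$ is a quotient of a finitely presented group with finite abelianization. Hence there are a finite connected simplicial complex $Y$ with $H^1(Y;\Z)=0$ and a simplicial map $\phi:Y\to K$ with $\phi_*\pi_1(Y)=H$.

We construct surjective simplicial maps $\phi_i:Y\to L_i$, starting with $L_0=\phi(Y)$ and $\phi_0=\phi$. If $H^1(L_i;\Z)\neq0$, choose a connected infinite cyclic cover $\widehat L_i\to L_i$. Since $H^1(Y;\Z)=0$, the map $\phi_i$ lifts to $\widehat L_i$. Let $\phi_{i+1}$ be a lift and $L_{i+1}$ its image. The projection $L_{i+1}\to L_i$ is surjective. If it were injective on vertices it would be an isomorphism, and the connected cover $\widehat L_i\to L_i$ would have a section, which is impossible. So $L_{i+1}$ has more vertices than $L_i$. No $L_i$ has more vertices than $Y$, so the construction stops at a finite connected complex $L$, of dimension at most two, with $b_1(L)=0$.

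The map $\phi$ factors through the projection $L\to K$, so the image $J$ of $\pi_1(L)$ in $G$ contains $H$. Applying Lemma \ref{adams} at each stage gives $H_2(L;\ell^2G)=0$. By \eqref{euler},
$$
1\,\leq\, 1+b_2(L)\,=\,\chi(L)\,=\,\frac1{|J|}-b_1^{(2)}(L;G)\,\leq\,\frac1{|J|}.
$$
Thus $J$ is trivial, and so is $H$.
\end{proof}

We now turn to normal subgroups. The dimension count in the next proof is the usual one (compare \cite{bieri}). It is used for coherent groups in \cite{bm} and \cite{kot}.

\begin{prop}\label{infinite}
Let $G$ have positive deficiency, and let $N$ be an infinite finitely generated normal subgroup such that $Q=G/N$ has an element of infinite order. Then the following hold:
\begin{enumerate}
\item $G$ has a finite $2$-dimensional classifying space, and $\chi(G)=0$;
\item $N$ is free;
\item $Q$ does not contain the fundamental group of a closed orientable surface of positive genus.
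\end{enumerate}
\end{prop}

\begin{proof}
Let $K$ be a finite $2$-complex with $\pi_1(K)=G$ and $\chi(K)\leq0$. By Theorem \ref{lg} and \eqref{euler}, $b_2^{(2)}(K)=\chi(K)$, so both numbers vanish. Theorem \ref{tower} gives (1), and shows that $G$ is locally indicable. By Theorem \ref{jl}, $N$ is of type $FP_2$. Since $n:={\rm cd}(N)$ is $1$ or $2$, the group $N$ is of type $FP$. Hence $H^n(N;\Z N)\neq0$ \cite[VIII.6.7]{brown}.

Let $Q_0\subset Q$ be infinite cyclic or a closed orientable surface group of positive genus, and put $d={\rm cd}(Q_0)$. Let $H$ be the preimage of $Q_0$ in $G$. The corner term of the Lyndon--Hochschild--Serre spectral sequence and Poincar\'e duality for $Q_0$ give
$$
H^{n+d}(H;\Z H)\,\cong\, H^d(Q_0;H^n(N;\Z H))\,\cong\, H_0(Q_0;H^n(N;\Z H)).
$$
The cohomology of $N$ commutes with direct sums, as $N$ is of type $FP$. So $H^n(N;\Z H)$ is a direct sum of copies of $H^n(N;\Z N)$, one for each coset of $N$ in $H$, and $Q_0$ permutes them simply transitively. The right-hand side is therefore isomorphic to $H^n(N;\Z N)\neq0$. It follows that $n+d\leq{\rm cd}(G)\leq2$.

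This excludes $d=2$, proving (3). Taking $Q_0$ infinite cyclic gives $n=1$, and (2) follows from Stallings' theorem.
\end{proof}

Finite kernels are handled by Kotschick's argument \cite[Section 5.1]{kot}, which we repeat in order to include non-compact curves.

\begin{lemma}\label{finite}
Let $G$ have positive deficiency, and let $N$ be a finite normal subgroup such that $Q=G/N$ is an infinite orbifold group of a curve. Then $N$ is trivial.
\end{lemma}

\begin{proof}
The centralizer $Z_G(N)$ has finite index in $G$. Its image in $Q$ contains a subgroup $Q_0$ of finite index which is free or a closed orientable surface group of positive genus. The preimage of $Q_0$ in $Z_G(N)$ is a central extension of $Q_0$ by the center $A$ of $N$. Its class in $H^2(Q_0;A)$ is zero in the free case. In the surface case it restricts to zero on a subgroup of index $|A|$. So there is a subgroup $G_0\subset Z_G(N)$ of finite index in $G$ with $G_0\cap N=\{1\}$.

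If $N$ has an element of prime order $p$, then $G_0\times\Z/p$ is a subgroup of finite index in $G$, and so has positive deficiency. But the K\"unneth formula gives
$$
b_2(G_0\times\Z/p\,;\mathbb F_p)\,\geq\, b_1(G_0;\mathbb F_p)+1\,=\,b_1(G_0\times\Z/p\,;\mathbb F_p),
$$
contrary to \eqref{morse}.
\end{proof}

\begin{cor}\label{kernel}
Let $G$ have positive deficiency. Let $N$ be a non-trivial finitely generated normal subgroup such that $Q=G/N$ is infinite and is the orbifold group of a curve $C$. Then $G$ is torsion-free, $N$ is free and $C$ is not compact. Moreover, either $N\cong\Z$ or $Q$ is virtually $\Z$.
\end{cor}

\begin{proof}
By Lemma \ref{finite}, $N$ is infinite, and Proposition \ref{infinite} gives the first three assertions. Let $e\geq 1$ be the rank of $N$. Let $G_0$ be the preimage of a free subgroup of finite index in $Q$, say of rank $s$. Then $0=\chi(G_0)=(1-e)(1-s)$, so $e=1$ or $s=1$.
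\end{proof}

\section{Pencils}\label{sec-pencils}

Throughout this section $X$ is a quasi-K\"ahler manifold and $G=\pi_1(X)$.

\subsection{Small first Betti number}

\begin{lemma}\label{small}
If $b_1(X)$ is $1$ or $2$, then $X$ has a pencil whose base $C$ satisfies $b_1(C)>0$.
\end{lemma}

\begin{proof}
By (H2), $q(X)\leq1$. If $q(X)=1$, the Albanese map sends $\ov X$ onto an elliptic curve. Its Stein factorization gives a pencil whose base has positive genus.

If $q(X)=0$, then $H^1(X;\C)=\Omega^1(X)$. Choose a non-zero $\omega\in\Omega^1(X)$ with periods in $2\pi i\Z$. Then $h=\exp\int\omega$ is a non-constant holomorphic map $X\to\C^*$. It is meromorphic on $\ov X$, because $\omega$ has logarithmic poles with integral residues. The base of the resulting pencil omits the zeros and poles of the function induced by $h$, so it has at least two punctures.
\end{proof}

\begin{lemma}\label{cstar}
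Suppose that $X$ has a pencil whose fiber group $N$ is free of rank at least two, and that $G/N\cong\Z$. Then some subgroup of finite index in $G$ has first Betti number at least three.
\end{lemma}

\begin{proof}
The only curve with orbifold group $\Z$ is $\C^*$ without cone points. After blowing up, the pencil is a holomorphic map $f:X\to\C^*$. Write $G=N\rtimes\langle t\rangle$.

Choose a characteristic subgroup $N_1\subset N$ of finite index and of rank at least six. Let $X_1\to X$ be the cover corresponding to $G_1=N_1\rtimes\langle t\rangle$. Since $NG_1=G$, the preimage in $X_1$ of a general fiber of $f$ is connected. Hence $X_1\to\C^*$ is a pencil, with fiber group $N\cap G_1=N_1$. We may therefore assume that $N$ has rank at least six.

Let $F$ be the fiber over a point near $0$, let $\ov F$ be its closure, and let $T$ be the monodromy along a small circle around $0$. There is a $T$-equivariant exact sequence
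$$
0\longrightarrow H^1(\ov F;\Q)\longrightarrow H^1(F;\Q)\longrightarrow\bigoplus_E\Q,
$$
where $E$ runs over the irreducible components of $\ov F\setminus F$, and $T$ acts on the last term by a permutation. By Theorem \ref{mono}, $(T^m-1)^3=0$ on $H^1(F;\Q)$ for some $m\geq1$.

The surjection $\pi_1(F)\to N$ embeds $V=H^1(N;\Q)$ in $H^1(F;\Q)$. The small circle generates $\pi_1(\C^*)=G/N$. So $T$ preserves $V$, and acts on it as conjugation by $t^{\pm1}$ does. As $(T^m-1)^3=0$, the kernel of $T^m-1$ on $V$ has dimension at least $\frac13\dim V\geq2$. Therefore
$$
b_1(N\rtimes\langle t^m\rangle)\,=\,1+\dim\ker\big((T^m-1)|_V\big)\,\geq\,3. \qedhere
$$
\end{proof}

\subsection{Large first Betti number}

The next lemma rests on the classical factorization of the Alexander ideal of a presentation of deficiency one. Alexander polynomials were combined with the structure of jump loci in \cite{dps08}.

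\begin{lemma}\label{grow}
If $G$ has positive deficiency and $b_1(G)\geq3$, then the first Betti numbers of the subgroups of finite index in $G$ are unbounded.
\end{lemma}

\begin{proof}
Put $b=b_1(G)$. Let $\Lambda\cong\C[t_1^{\pm1},\dots,t_b^{\pm1}]$ be the group algebra of $H_1(G;\Z)/{\rm torsion}$, and let $I$ be its augmentation ideal. We regard elements of $\Lambda$ as functions on the identity component $\mathbb T$ of ${\rm Hom}(G,\C^*)$.

Adding trivial relations if necessary, present $G$ with generators $x_1,\dots,x_n$ and exactly $n-1$ relations. Let $A$ be the $(n-1)\times n$ matrix of Fox derivatives over $\Lambda$, and let $v$ be the column vector with entries $x_j-1$. Then $Av=0$. The vector $w$ of signed maximal minors of $A$ also satisfies $Aw=0$, and $w=0$ unless $A$ has rank $n-1$. So $w=\Delta v$ for some $\Delta$ in the fraction field of $\Lambda$. The entries of $v$ generate $I$, which lies in no proper principal ideal because $b\geq2$. As $\Lambda$ is factorial, $\Delta\in\Lambda$.

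At the trivial character, $A$ has rank $n-b$. After row operations over $\C$, it thus has $b-1$ rows with entries in $I$. So its maximal minors lie in $I^{b-1}\subset I^2$. Hence $\Delta I\subset I^2$, and $\Delta(1)=0$. The zero set of $\Delta$ in $\mathbb T$ therefore has dimension at least $b-1$ at $1$.

If $\rho\neq1$ is a zero of $\Delta$, the space $\ker A(\rho)$ of $1$-cocycles has dimension at least two, while the coboundaries form a line. So $H^1(G;\C_\rho)\neq0$. By Theorem \ref{bw}, the set of characters with this property contains a translate of a positive-dimensional subtorus passing through $1$. This translate is itself a subtorus, so it contains infinitely many torsion characters $\rho_1,\rho_2,\dots$. If $G_s$ is the intersection of the kernels of $\rho_1,\dots,\rho_s$, then $H^1(G_s;\C)$ contains $\bigoplus_{i\leq s}H^1(G;\C_{\rho_i})$. Hence $b_1(G_s)\geq s$.
\end{proof}

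Next comes a logarithmic form of the Castelnuovo--de Franchis count, whose compact form was applied to groups with few relations in \cite{amoros}.

\begin{lemma}\label{cdf}
If $G$ has positive deficiency and $b_1(G)\geq6$, then $X$ has a pencil whose base $C$ satisfies $b_1(C)\geq2$.
\end{lemma}

\begin{proof}
Put $d=\dim\Omega^1(X)$ and $q=q(X)$. Suppose that no two linearly independent forms in $\Omega^1(X)$ have zero wedge product. The cone of decomposable elements in $\bigwedge^2\Omega^1(X)$ has dimension $2d-3$, and it meets the kernel of $\bigwedge^2\Omega^1(X)\to\Omega^2(X)$ only in $0$. So the image of this map has dimension at least $2d-3$. For the same reason, the products of holomorphic $1$-forms on $\ov X$ span a space of dimension at least $2q-3$, and so do their conjugates. (This is vacuous if $q\leq1$.)

Cup products of classes of degree one lie in $H^2(G;\C)\subset H^2(X;\C)$. Hence (H1)--(H3) give
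$$
b_2(G)\,\geq\,(2d-3)+(2q-3)\,=\,2b_1(G)-6\,\geq\, b_1(G),
$$
contrary to \eqref{morse}.

There are thus linearly independent $\omega_1,\omega_2\in\Omega^1(X)$ with $\omega_2=h\omega_1$, where $h$ is a non-constant meromorphic function on $\ov X$. Both forms are closed, so $dh\wedge\omega_1=0$. Therefore both vanish on the general fiber of the pencil defined by $h$. Their classes are independent and vanish on its fiber group $N$. So $b_1(C)=b_1(G/N)\geq2$.
\end{proof}

\begin{lemma}\label{descent}
Let $\pi:X_1\to X$ be a finite Galois cover. Suppose that $X_1$ has a pencil $f_1$ whose base $C_1$ satisfies $b_1(C_1)>0$, and whose fiber group $N_1$ is normal in $G$. Then $X$ has a pencil whose fiber group contains $N_1$ with finite index.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the deck group and $h$ the function defining $f_1$. By (H2), $C_1$ carries a non-zero logarithmic $1$-form. Let $\omega\in\Omega^1(X_1)$ be its pull-back. Then $\omega\wedge dh=0$, and the class of $\omega$ vanishes on $N_1$.

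Let $\gamma\in\Gamma$. Since $N_1$ is normal in $G$, the class of $\gamma^*\omega$ also vanishes on $N_1$. By (H1), applied to a general fiber of $f_1$, the form $\gamma^*\omega$ restricts to zero on that fiber. Thus $\gamma^*\omega\wedge dh=0$. We also have $\gamma^*\omega\wedge d(\gamma^*h)=0$, and so
$$
dh\wedge d(\gamma^*h)=0\qquad\text{for all }\gamma\in\Gamma.
$$
The elementary symmetric functions of the $\gamma^*h$ descend to $\ov X$. They are not all constant, as $h$ is not. Let $s$ be a non-constant one, and let $f$ be the pencil on $X$ that it defines. Then $dh\wedge d(\pi^*s)=0$.

Choose a dense Zariski open set $W\subset X$ such that the blow-ups are isomorphisms over $W$ and over $W_1=\pi^{-1}(W)$, and such that $f|_W$ and $f_1|_{W_1}$ are submersions. The maps $f\circ\pi$ and $f_1$ define the same foliation of $W_1$. For general fibers $F$ of $f$ and $F_1$ of $f_1$, the sets $F\cap W$ and $F_1\cap W_1$ are connected, hence are leaves. All but finitely many leaves arise in this way. We can therefore choose general fibers such that $\pi$ restricts to a finite covering $F_1\cap W_1\to F\cap W$. The maps $\pi_1(F\cap W)\to\pi_1(F)$ and $\pi_1(F_1\cap W_1)\to\pi_1(F_1)$ are surjective, as only proper analytic subsets have been removed. So $N_1$ is a subgroup of finite index in the fiber group of $f$.
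\end{proof}

\subsection{A pencil with cyclic fiber group}

\begin{theorem}\label{pencil}
If $G$ has positive deficiency, then $X$ has a pencil whose fiber group $N$ has infinite index in $G$ and is either trivial or infinite cyclic.
\end{theorem}

\begin{proof}
Suppose first that some subgroup of finite index in $G$ has first Betti number at least three. Apply Lemma \ref{grow} to the corresponding cover, and recall that $b_1$ does not decrease on passing to finite covers. We obtain a finite Galois cover $X_1\to X$ whose group $G_1$ has $b_1(G_1)\geq6$. By Lemma \ref{cdf}, $X_1$ has a pencil with fiber group $N_1$ such that $Q_1=G_1/N_1$ has $b_1(Q_1)\geq2$. In particular $Q_1$ is infinite and not virtually $\Z$. By Corollary \ref{kernel}, $N_1$ is cyclic.

It follows that $b_1(Q_1)\geq5$, so $Q_1$ has no non-trivial cyclic normal subgroup. Thus $N_1$ contains every cyclic normal subgroup of $G_1$. It is therefore characteristic in $G_1$, and normal in $G$. By Lemma \ref{descent}, $X$ has a pencil whose fiber group $N$ contains $N_1$ with finite index. Then $N$ is virtually cyclic and $G/N$ is infinite. By Corollary \ref{kernel}, $N$ is free, hence trivial or infinite cyclic.

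Suppose now that every subgroup of finite index in $G$ has first Betti number at most two. We have $b_1(G)\geq1$ by \eqref{morse}. Lemma \ref{small} gives a pencil whose fiber group $N$ satisfies $b_1(G/N)>0$. Assume that $N$ is neither trivial nor infinite cyclic. By Corollary \ref{kernel}, $N$ is free of rank at least two, and $G/N$ is a virtually cyclic group of type (II). The only such group is $\Z$. Lemma \ref{cstar} now contradicts our assumption on the Betti numbers.
\end{proof}

\section{Orbifold Groups and Their Extensions}\label{sec-orb}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $X$ be a quasi-K\"ahler manifold whose fundamental group $G$ has positive deficiency. Then $G$ is of type {\rm (I)}, {\rm (II)} or {\rm (III)}. If $X$ is compact, then $G$ is of type {\rm (I)}.
\end{theorem}

\begin{proof}
Take the pencil given by Theorem \ref{pencil}, with base $C$ and fiber group $N$. If $N$ is trivial, then $G$ is the orbifold group of $C$, and $b_1(C)=b_1(G)>0$. So $G$ is of type (I) if $C$ is compact, and of type (II) otherwise.

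Let $N=\langle z\rangle$ be infinite cyclic. By Corollary \ref{kernel}, $G$ is torsion-free and $C$ is not compact. In particular, this case does not occur for compact $X$. Write
$$
G/N\,=\,\Z^{*r}*\Z/m_1*\dots*\Z/m_k .
$$
Then $G$ is the free product of the preimages of the $r+k$ cyclic factors, amalgamated along $N$. The preimage of the $i$-th infinite cyclic factor is $\langle z,x_i\mid x_izx_i^{-1}=z^{\epsilon_i}\rangle$ with $\epsilon_i=\pm1$. The preimage of $\Z/m_j$ is torsion-free and contains $\langle z\rangle$ with index $m_j$. So it is infinite cyclic, and one of its two generators $u_j$ satisfies $u_j^{m_j}=z$. Hence $G$ is of type (III).
\end{proof}

The presentations (I), (II) and (III) have deficiency $2g-1$, $r$ and $1$. By \eqref{morse}, these are the deficiencies of the groups. Indeed, the rational Betti numbers $(b_1,b_2)$ are $(2g,1)$ for type (I) and $(r,0)$ for type (II). A group of type (III) is the fundamental group of a finite graph of infinite cyclic groups, so it has a $2$-dimensional classifying space with $\chi=0$, and $b_1-b_2=1$. Corollary \ref{intro-def1} follows from this computation, Theorem \ref{main} and the examples in Section \ref{examples}.

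\begin{proof}[Proof of Corollary \ref{intro-1rel}]
Each group in the list is finite cyclic or of one of the three types. So it is quasi-projective by Section \ref{examples}.

Conversely, let $G$ be a quasi-K\"ahler group with $n$ generators and one relation. Cyclic groups appear in (2), so assume $n\geq2$. Then Theorem \ref{main} applies.

In a one-relator group every torsion element is conjugate into one fixed finite cyclic subgroup \cite{fks}. So there is only one conjugacy class of maximal finite cyclic subgroups. If $G$ is of type (I) or (II), this forces $k\leq1$, and we obtain (1) or (2).

If $G$ is of type (III), then $n-1\leq\df(G)=1$, so $n=2$. Grushko's theorem, applied to $G/\langle z\rangle$, gives $r+k\leq2$. The case $(r,k)=(2,0)$ is excluded, since then $b_1(G;\mathbb F_2)=3$. The cases $(0,0)$ and $(0,1)$ give $\Z$. The case $(0,2)$ gives (3), and the cases $(1,0)$ and $(1,1)$ give (4).
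\end{proof}

\subsection{Examples}\label{examples}

To complete the proof of Theorem \ref{intro-main}, we realize the listed groups by standard quotient constructions. By a theorem of Serre, every finite group acts freely on some simply connected smooth projective variety (see \cite[Chapter 1]{abckt}). In particular, finite groups are projective.

Let $Q$ be an infinite orbifold group of a curve $C$, acting on the plane or disc $U$ as in Section \ref{prelim-orb}. Let $Q_1\subset Q$ be a torsion-free normal subgroup of finite index. Then $C_1=U/Q_1$ is a finite branched cover of $C$. Hence it is an algebraic curve, on which $\Gamma=Q/Q_1$ acts algebraically.

Choose a simply connected smooth projective variety $P$ with a free action of $\Gamma$. Then
$$
(U\times P)/Q\,=\,(C_1\times P)/\Gamma
$$
is a smooth quasi-projective variety with fundamental group $Q$, and it is projective if $C$ is compact. This realizes types (I) and (II).

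Now let $G$ be of type (III). If $r=0$ and $k\leq1$, then $G\cong\Z=\pi_1(\C^*)$. Otherwise $Q=G/\langle z\rangle$ is infinite. It is the orbifold group of the affine line with $r$ punctures and $k$ cone points, the image of $u_j$ being $c_j$. Let $G$ act on $U$ through $Q$, and on $\C$ by
$$
z\cdot w=w+1,\qquad u_j\cdot w=w+\frac1{m_j},\qquad x_i\cdot w=\epsilon_iw .
$$
These formulas respect the relations. An element of $G$ fixing a point of $U$ is conjugate to a power of $z$ or of some $u_j$. Unless it is trivial, it acts on $\C$ by a non-zero translation. So the diagonal action on $U\times\C$ is free. It is properly discontinuous because the actions of $Q$ on $U$ and of $\langle z\rangle$ on $\C$ are. Hence $X=(U\times\C)/G$ has fundamental group $G$.

Dividing first by $\langle z\rangle$ gives $X=(U\times\C^*)/Q$. Here $Q$ acts on $\C^*$ by maps $\zeta\mapsto\lambda\zeta^{\pm1}$ with $\lambda^{m_1\cdots m_k}=1$, and these form a finite group. We may thus choose $Q_1$ to act trivially on $\C^*$. Then $X=(C_1\times\C^*)/\Gamma$ is the quotient of a smooth affine surface by a free algebraic action of a finite group. So $X$ is a smooth affine surface with fundamental group $G$.

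\end{document}
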